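\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\dot{\mathcal{H}}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\vS}{\vec{S}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Nonradial supercritical waves]{Blow-up of the critical Sobolev norm for nonscattering solutions of defocusing supercritical wave equations on $\R^3$, without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing wave equation on $\R^3$ with any energy-supercritical power and arbitrary data in the critical Sobolev space. We prove that a solution either scatters, or has a critical norm that tends to infinity at the maximal time of existence. No symmetry is assumed. We also prove that every solution, bounded or not, has an asymptotic profile at its maximal time. It scatters exactly when this profile belongs to the critical space and no energy escapes to infinite frequency. The main tool is a stability theorem in the energy norm, uniform in time, which rests on an interaction Morawetz inequality for the difference of two solutions.
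\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Can a nonscattering solution of a supercritical dispersive equation return to a bounded subset of the critical space at times arbitrarily close to its maximal time? Duyckaerts and Roy \cite{DR} showed that it cannot, for radial waves on $\R^3$. In this article we remove the symmetry assumption in the defocusing case. We consider real solutions of
\begin{equation}\label{NLW}
\partial_{tt}w-\Delta w+|w|^{p-1}w=0,\qquad x\in\R^3,\quad p>5,
\end{equation}
with $\vec w=(w,\partial_tw)$ in the critical space
$$\HH^{s_c}=\dot H^{s_c}\times\dot H^{s_c-1},\qquad s_c=\frac32-\frac2{p-1}>1.$$
The equation is locally well-posed in $\HH^{s_c}$, whose norm is invariant under the scaling $w\mapsto\lambda^{\frac2{p-1}}w(\lambda t,\lambda x)$. Let $T_+$ be the maximal time of existence and $\vS(t)$ the linear group. The solution \emph{scatters} if $T_+=\infty$ and $\vS(-t)\vec w(t)$ converges in $\HH^{s_c}$. The energy
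$$\EE(w_0,w_1)=\int_{\R^3}\frac12|\nabla w_0|^2+\frac12w_1^2+\frac1{p+1}|w_0|^{p+1}\,dx$$
is conserved when finite, but it does not control the critical norm.

Kenig and Merle \cite{KM} proved that a radial solution which is bounded in $\HH^{s_c}$ on all of $[0,T_+)$ scatters. Killip and Visan \cite{KV} obtained this for general data when $p$ is an odd integer. See \cite{DKM} for radial focusing equations and \cite{Bu} for higher dimensions. In \cite{DR}, a bound along one sequence $t_n\to T_+$ was shown to suffice for radial solutions, with either sign of the nonlinearity. This was extended in \cite{DY}, again under radial symmetry. Our main result is the following.

\begin{thm}\label{T1}
Let $p>5$ and let $w$ be any solution of \eqref{NLW} with data in $\HH^{s_c}$. Then either
$$\lim_{t\to T_+}\|\vec w(t)\|_{\HH^{s_c}}=+\infty,$$
or $T_+=+\infty$ and $w$ scatters. The same holds for negative times.
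\end{thm}

This contains the scattering theorem of \cite{KV}, and is the wave analogue of Seregin's theorem \cite{Se} on the $L^3$ norm for Navier--Stokes. The earlier methods do not seem to reach it. A bound at the times $t_n$ gives no control in between, so the minimal solutions of \cite{KM,KV} are not available. The channels of energy of \cite{DR} identify the nonradiative profiles through an ordinary differential equation, which requires symmetry.

Theorem \ref{T1} follows from a statement about all solutions, with no a priori bound. Below, $P_{\le M}$ and $P_{>M}$ are Littlewood--Paley projections.

\begin{thm}\label{T2}
Let $p>5$ and let $w$ be any solution of \eqref{NLW} with data in $\HH^{s_c}$. The time $T_+$ may be finite or infinite.
\begin{enumerate}
\item[(a)] There exists $g\in\HH^{s_c}+\HH^1$ such that, for every $M>0$,
$$P_{\le M}\vS(-t)\vec w(t)\longrightarrow P_{\le M}\,g\quad\text{in }\HH^{s_c}\text{ as }t\to T_+.$$
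\item[(b)] The solution is global and scatters if and only if
\begin{equation}\label{crit}
g\in\HH^{s_c}\quad\text{and}\quad\liminf_{M\to\infty}\,\liminf_{t\to T_+}\,\EE\big(P_{>M}\vec w(t)\big)=0.
\end{equation}
\end{enumerate}
\end{thm}

Thus a singularity, at finite or infinite time, must leave a profile outside the critical space or send a positive amount of energy to infinite frequency. Blow-up is known to occur for defocusing systems on $\R^3$ \cite{Tao}, and for the scalar defocusing equation in higher dimensions \cite{CIP,SWZ}. We do not decide whether it occurs for \eqref{NLW}, and we give no rate in Theorem \ref{T1}. The defocusing sign is essential to our argument.

\medskip

The proof is a weak--strong uniqueness argument, run backward from $T_+$. We split $\vec w(t_n)$ at a frequency $M$, let $v$ be the solution with the low frequencies as data, and show that $h=w-v$ stays small in the energy norm. Struwe \cite{St} introduced the energy of such a difference for supercritical waves, with $v$ smooth. His Gronwall argument has constants that degenerate as $M\to\infty$. We need a bound which is uniform in $M$ or, after rescaling, uniform in time. The obstruction is the term $\iint|\partial_tv|\,|h|^p$. A small and very concentrated part of $h$, about which only its energy is known, might persist and absorb energy from $v$.

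We exclude this by an interaction Morawetz inequality, which bounds
$$\iiint\frac{|h(t,x)|^{p+1}\,e(t,y)}{\jb{x-y}}\,dx\,dy\,dt,$$
where $e$ is the energy density of $h$. By finite speed of propagation, this quantity controls the interaction of $|h|^{p+1}$ with itself along light cones, and hence its coupling with any smooth wave. The inequality has an error term of the size of $h^2$ integrated along the paths of the energy. For free waves this is the endpoint $L^2_tL^\infty_x$, which fails on $\R^3$ \cite{KlM,MS}. We prove that a localized form of it holds along curves of speed at most one, and this suffices.

Several ideas are borrowed. The splitting of the data goes back to Calder\'on \cite{Ca}, and is used for Navier--Stokes blow-up criteria in \cite{AB}. Interaction Morawetz inequalities were introduced for Schr\"odinger equations in \cite{CKSTT}. Their derivation from one-dimensional projections is found in \cite{CGT,PV}, and their relation to determinants of conserved tensors in \cite{Serre}. The use of the flux in Kirchhoff's formula is classical \cite{Ra,Gr}.

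Section \ref{S2} contains preliminaries. The relative energy is defined in Section \ref{S3}, and the interaction inequality is proved in Section \ref{S4}. Section \ref{S5} gives the stability result, and Section \ref{S6} the proofs of the theorems. The estimate along curves is proved in the appendix.

\subsection*{Notation}
Implicit constants depend only on $p$. We write $z=(t,x)$, $\partial=\nabla_{t,x}$, $\Box=\partial_{tt}-\Delta$, $D=\sqrt{-\Delta}$ and $\jb x=(1+|x|^2)^{1/2}$. The Minkowski product is $m(X,Y)=X^0Y^0-\sum_{j=1}^3X^jY^j$. We set $f(u)=|u|^{p-1}u$ and $F(u)=|u|^{p+1}/(p+1)$.

The group $\vS(t)$ is unitary on each $\HH^s=\dot H^s\times\dot H^{s-1}$, and $S(t)$ is its first component. The symbol of $P_{\le M}$ is radial and nonincreasing, equals $1$ for $|\xi|\le M$, and vanishes for $|\xi|\ge2M$. We put $P_{>M}=1-P_{\le M}$ and $P_k=P_{\le k}-P_{\le k/2}$. Sums over $k$, $r$, $\rho$ are dyadic. Finally,
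$$Z(I)=L^{p-1}_t(I,L_x^{3(p-1)}),\qquad s_*=\frac32-\frac3{p+1},\qquad\sigma=\frac12\Big(s_c+\frac32\Big),$$
so that $1<s_*<s_c<\sigma<\frac32$.

\section{Preliminaries}\label{S2}

\subsection{Local well-posedness}
We use the Strichartz estimates \cite{GV}
\begin{equation}\label{Str}
\|S(t)g\|_{L^q_tL^r_x}\lesssim\|g\|_{\HH^s},\qquad\tfrac1q+\tfrac1r\le\tfrac12,\quad\tfrac1q+\tfrac3r=\tfrac32-s,\quad r<\infty.
\end{equation}
For $s=s_c$ they include the norm $Z$. The fractional chain rule \cite{CW}, the Gagliardo--Nirenberg inequality and Sobolev embedding give
$$\|f(u)\|_{\dot H^{s-1}}\lesssim\|u\|_{L^{3(p-1)}}^{p-1}\|u\|_{\dot H^s},\qquad s\in\{s_c,\sigma,3\}.$$
The usual contraction argument then yields the following standard facts (compare \cite{KM,KV}).

\begin{prop}\label{LWP}
\begin{enumerate}
\item[(a)] For each $A>0$ there is $\delta(A)>0$ with the following property. If $t_0\in I$, $\|g\|_{\HH^{s_c}}\le A$ and $\|S(t-t_0)g\|_{Z(I)}\le\delta\le\delta(A)$, then the solution with data $g$ at $t_0$ is defined on $I$, and its $Z(I)$ norm is at most $2\delta$.
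\item[(b)] If $\|w\|_{Z([0,T_+))}<\infty$, then $T_+=\infty$ and $w$ scatters.
\item[(c)] On compact subintervals of the interval of existence, the solution depends continuously on its data, and $\HH^\sigma$ and $\HH^3$ regularity persist. If $\|v\|_{Z(I)}$ is below a constant depending only on $p$, then
$$\sup_I\|\vec v\|_{\HH^s}+\|f(v)\|_{L^1(I,\dot H^{s-1})}\lesssim\|\vec v(t_0)\|_{\HH^s},\qquad s\in\{s_c,\sigma,3\}.$$
\end{enumerate}
\end{prop}

We measure the size of $g\in\HH^{s_c}$ near the frequency $M$ by
$$c_M(g)=M^{s_c-\sigma}\|P_{\le M}g\|_{\HH^\sigma}+M^{s_c-1}\EE(P_{>M}g)^{1/2}.$$
This quantity is invariant when $g$ and $M$ are rescaled together. If $g$ has Fourier support in $\{|\xi|\ge M\}$, the embedding $\dot H^{s_*}\subset L^{p+1}$ gives
\begin{equation}\label{high}
M^{2(s_c-1)}\EE(g)\lesssim a^2+a^{p+1},\qquad a=M^{s_c-s_*}\|g\|_{\HH^{s_*}}.
\end{equation}
By dominated convergence, for every $g\in\HH^{s_c}$,
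\begin{equation}\label{env}
M^{s_c-s_*}\|P_{>M}g\|_{\HH^{s_*}}+c_M(g)\longrightarrow0\quad\text{as }M\to0\text{ and as }M\to\infty.
\end{equation}

\subsection{Free waves near a causal curve}

\begin{prop}\label{curve}
Let $I$ be a compact interval and let $\gamma:I\to\R^3$ be $1$-Lipschitz. Then, uniformly in $I$ and $\gamma$,
$$\int_I\int_{\R^3}\frac{|S(t)g(x)|^2}{\jb{x-\gamma(t)}^3}\,dx\,dt\lesssim\|g\|^2_{\HH^{7/10}\cap\HH^1}.$$
\end{prop}

The proof is given in Appendix \ref{App}.

\section{Relative energy}\label{S3}

\subsection{Definition}
In Sections \ref{S3} and \ref{S4} and in Lemma \ref{ret}, $I=[t_0,t_1]$ is a compact interval. The solutions $v,w$ of \eqref{NLW} satisfy $\vec v,\vec w\in C(I,\HH^{s_c}\cap\HH^3)$, and $h=w-v$ satisfies $\vec h(t_0)\in H^1\times L^2$. Since $f(v),f(w)\in C(I,L^2)$, we have $\vec h\in C(I,H^3\times H^2)$. This justifies the integrations by parts below. No constant will depend on $I$, $v$ or $w$.

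Set
\begin{gather*}
V=F(v+h)-F(v)-f(v)h,\qquad H=f(v+h)-f(v),\\
N=H-f'(v)h,\qquad W=\tfrac12hH-V,\qquad U=|h|^{p+1}.
\end{gather*}
Taylor's formula gives
\begin{equation}\label{alg}
V\approx U+|v|^{p-1}h^2,\quad|H|\lesssim|v|^{p-1}|h|+|h|^p,\quad|N|\lesssim|v|^{p-2}h^2+|h|^p.
\end{equation}
Moreover, for some $c,C>0$,
\begin{equation}\label{Wpos}
W\ge cU-C|v|^{p-1}h^2.
\end{equation}
Indeed, $W$ is homogeneous in $(v,h)$ and equals $(\frac12-\frac1{p+1})U$ when $v=0$. This proves \eqref{Wpos} when $|v|/|h|$ is small, and otherwise $|W|+U\lesssim|v|^{p-1}h^2$.

Since $\Box h+H=0$, the Lagrangian satisfies
\begin{equation}\label{virial}
L:=\tfrac12\big((\partial_th)^2-|\nabla h|^2\big)-V=W+\tfrac14\Box(h^2).
\end{equation}
Let $b=|\partial v|\,|N|$ and $d(x)=\int_Ib(t,x)\,dt$. For constant vectors $X,Y$, define
$$T(X,Y)=(Xh)(Yh)-m(X,Y)L+d\,X^0Y^0.$$
The last term is a static, and hence conserved, density. It is added to absorb the source in the local energy inequalities. The vector field $J_X$ defined by $m(J_X,Y)=T(X,Y)$ satisfies
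\begin{equation}\label{div}
\operatorname{div}_{t,x}J_X=(Xv)N.
\end{equation}
In particular, the energy density $e=\frac12|\partial h|^2+V+d$ obeys
\begin{equation}\label{energy}
\partial_te-\operatorname{div}(\partial_th\nabla h)=\partial_tv\,N,\qquad e-d-|\partial_th\nabla h|\ge V.
\end{equation}
We put
\begin{gather*}
E=\sup_{t\in I}\int e(t,x)\,dx,\qquad E(z,r)=\int_{|y-x|\le4(1+r)}e(t,y)\,dy,\\
\Phi=e*_x\jb x^{-1},\qquad\Theta=e*_x\jb x^{-3},\qquad\II=\iint U\Phi.
\end{gather*}
Double integrals without limits are over $I\times\R^3$, and $U$ is extended by zero outside this set. Note that $\iint b\le E$, and
\begin{equation}\label{sums}
E(z,r)\lesssim(1+r)\Phi(z),\qquad\sum_{r\ge1}r^{-j}E(z,r)\lesssim\big(e*_x\jb x^{-j}\big)(z),\quad j=1,2,3.
\end{equation}

\subsection{Finite speed of propagation}

\begin{lem}\label{fsp}
\begin{enumerate}
\item[(a)] If $\Omega$ is a ball or a spherical shell and $t,t'\in I$, then
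$$\int_\Omega e(t,y)\,dy\le2\int_{\operatorname{dist}(y,\Omega)\le|t-t'|}e(t',y)\,dy.$$
\item[(b)] If $\theta:\R^3\to\R$ is $1$-Lipschitz, $z=(t,x)\in I\times\R^3$ and $r>0$, then
$$\int_{|y-x|\le2r,\ |\theta(y)-t|\le2r}U(\theta(y),y)\,dy\lesssim E(z,r).$$
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{energy}, the flux of $e-d$ through a $1$-Lipschitz graph has density at least $V\gtrsim U$. The integral of the source over a region is bounded by that of $d$ over its spatial projection. For (a), integrate \eqref{energy} over the truncated cone joining the two sets. For the part of (b) where $\theta\ge t$, integrate it over
$$\big\{(t',y):\ t\le t'\le\min(\theta(y),\,t+4r-|y-x|,\,t_1)\big\}.$$
The part where $\theta\le t$ is symmetric.
\end{proof}

\subsection{Weighted estimates for free waves}

\begin{lem}\label{couple}
For every dyadic $k$ and every $\varphi\in L^2$,
$$\iint|e^{\pm itD}P_k\varphi|\,U\lesssim(k^{1/2}+k)\,\II^{1/2}\|\varphi\|_{L^2}.$$
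\end{lem}

\begin{proof}
Let $K_k$ be the kernel of $e^{\pm itD}P_k^2$. By duality, the square of the best constant is at most $\iint U\,(|K_k|*U)$. In polar coordinates one finds
$$|K_k(t,x)|\lesssim k^3\big(1+k|t|+k|x|\big)^{-1}\big(1+k\big||t|-|x|\big|\big)^{-2}.$$
Decompose dyadically in $|t|+|x|$, and foliate each piece by the graphs $t'=t\pm|y-x|+s$, $s\in\R$. Lemma \ref{fsp}(b) and \eqref{sums} give
$$(|K_k|*U)(z)\lesssim\sum_{r\ge1/k}\frac{k^2}r\cdot\frac1k\,E(z,r)\lesssim(k+k^2)\Phi(z).\qedhere$$
\end{proof}

\begin{lem}\label{weighted}
We have $\iint|S(t)g|^2\,\Theta\lesssim E\,\|g\|^2_{\HH^{7/10}\cap\HH^1}$.
\end{lem}

\begin{proof}
The left-hand side is $\iint ea$, where $a=|S(t)g|^2*_x\jb x^{-3}$. The function $a$ is bounded, continuous, and Lipschitz in $x$. Let
$$\Lambda(t,x)=\sup_\gamma\int_t^{t_1}a(s,\gamma(s))\,ds,$$
where $\gamma$ ranges over $1$-Lipschitz curves with $\gamma(t)=x$. Then $\Lambda$ is Lipschitz and vanishes at $t_1$. By Proposition \ref{curve}, $0\le\Lambda\lesssim\|g\|^2_{\HH^{7/10}\cap\HH^1}$.

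Considering curves that begin with a short segment, we obtain $\partial_t\Lambda+|\nabla\Lambda|+a\le0$ almost everywhere. Multiplying \eqref{energy} by $\Lambda$ therefore gives
$$\iint ea\le\int(e\Lambda)(t_0)\,dx+\iint b\Lambda\le2E\sup\Lambda.\qedhere$$
\end{proof}

\section{Interaction Morawetz inequality}\label{S4}

\begin{prop}\label{IM}
In the setting of Section \ref{S3},
$$\II\lesssim E^2+\iint|v|^{p-1}h^2\,\Phi+\iint h^2\,\Theta.$$
\end{prop}

\begin{proof}
Extend $T$, $L$ and $e$ by zero outside $I\times\R^3$. By \eqref{div}, $\operatorname{div}J_X$ is then a measure on $\R^4$ of mass $\lesssim|X|E$. Fix an even, nonnegative $\chi\in C_c^\infty(\R^4)$ which is positive near $0$.

Let $\mathcal M$ be the manifold of pairs $(X_0,X_1)$ such that
$$m(X_0,X_0)=1,\qquad m(X_1,X_1)=-1,\qquad m(X_0,X_1)=0.$$
Fix a probability measure $\mu$ on $\mathcal M$ with a smooth, compactly supported density, positive at $(\partial_t,\omega\cdot\nabla)$ for every $\omega\in S^2$. For a pair in the support of $\mu$, let
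$$\pi(z)=\big(m(z,X_0),m(z,X_1)\big),\qquad\Pi=\ker\pi.$$
The plane $\Pi$ is spacelike.

\medskip\noindent\emph{Step 1. A two-dimensional inequality.}
Let $A_{ij}(s_0,s_1)$ be the push-forward by $\pi$ of $\chi*T(X_i,X_j)$. It is smooth, and all its derivatives are integrable on $\R^2$. The functions $\nu_j=\partial_0A_{0j}+\partial_1A_{1j}$ satisfy $\|\nu_j\|_{L^1}\lesssim E$. Since $|T(X_0,X_1)|\le T(X_0,X_0)$,
$$\int|A_{01}|\,ds_1\le\int A_{00}\,ds_1\le\|\nu_0\|_{L^1}\qquad\text{for all }s_0.$$
Put $\zeta=\int_{-\infty}^{s_1}A_{00}$, so that $|\zeta|\lesssim E$. Then
$$\det A=A_{01}\partial_0\zeta+A_{11}\partial_1\zeta-A_{01}\int_{-\infty}^{s_1}\nu_0.$$
An integration by parts yields
\begin{equation}\label{det}
\int_{\R^2}\det A\lesssim E^2.
\end{equation}

\medskip\noindent\emph{Step 2. Lower bound for the determinant.}
Let $\kappa=\chi*\chi*(\delta_0\circ\pi)$, an even nonnegative function on $\R^4$. Write $T_{ij}=T(X_i,X_j)(z)$, and use primes for values at $z'$. Then
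$$\int\det A=\frac12\int_{\R^4\times\R^4}\kappa(z-z')\big(T_{00}T'_{11}+T_{11}T'_{00}-2T_{01}T'_{01}\big)\,dz\,dz'.$$
We have $T_{00}=S_{00}-L$, $T_{11}=S_{11}+L$ and $T_{01}=S_{01}$, where the matrix
$$S_{ij}=(X_ih)(X_jh)+d\,X_i^0X_j^0$$
is positive semidefinite. Moreover $S_{00}-S_{11}=2L+q$, with
$$q=2V+|\partial_\Pi h|^2+d\big((X_0^0)^2-(X_1^0)^2\big)\ge2V+|\partial_\Pi h|^2+d.$$
Here $|\partial_\Pi h|$ is the norm of the restriction of $\partial h$ to $\Pi$, for the metric $-m$. The bracket in the integral therefore equals
$$\big(S_{00}S'_{11}+S_{11}S'_{00}-2S_{01}S'_{01}\big)+2LL'+Lq'+L'q.$$
The first term is nonnegative. The term $LL'$ contributes the square of the $L^2$ norm of the push-forward of $\chi*L$, which is also nonnegative. Averaging \eqref{det} in $\mu$, we obtain
\begin{equation}\label{LPsi}
\iint L\Psi\lesssim E^2,\qquad\Psi=\int_{\mathcal M}\kappa*q\,d\mu\ge0.
\end{equation}

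\medskip\noindent\emph{Step 3. The weight $\Psi$.}
We claim that, on $I\times\R^3$,
\begin{equation}\label{Psi}
|\partial^j\Psi|\lesssim e*_x\jb x^{-1-j}\quad(j=0,1,2),\qquad\Phi\lesssim\Psi+\frac E{|I|}.
\end{equation}

Fix $z\ne0$. The map $(X_0,X_1)\mapsto\pi(z)$ is a submersion at its zeros. Indeed, at such a zero $z$ is spacelike, and either vector can be moved in the direction of $z$. Hence, for $a$ smooth on $\mathcal M$, the kernel $\int\delta_0(\pi(z))\,a\,d\mu$ is smooth away from $0$ and homogeneous of degree $-2$. After convolution with $\chi*\chi$, its derivatives of order $j$ are $O(\jb z^{-2-j})$.

Now $q$ is a combination of $V$, $d$ and the products $\partial_\alpha h\,\partial_\beta h$, with coefficients that are smooth on $\mathcal M$. Thus, by Lemma \ref{fsp}(a),
$$|\partial^j\Psi(z)|\lesssim\int\jb{z-z'}^{-2-j}e(z')\,dz'\lesssim\sum_{r\ge1}r^{-1-j}E(z,r).$$
By \eqref{sums}, this proves the upper bounds.

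For the lower bound, let $z=(0,x)$ with $|x|=1$. The planes $\Pi\ni z$ that occur with positive density span $\R^4$. Therefore the quadratic form
$$\xi\mapsto\int\delta_0(\pi(z))\,|\xi_\Pi|^2\,d\mu$$
is positive definite. By compactness and homogeneity, it is $\gtrsim|z|^{-2}|\xi|^2$ whenever $|t|/|x|$ is small. After convolution with $\chi*\chi$ we obtain, for some $c\in(0,1)$,
$$\Psi(t,x)\gtrsim\int_{|t'-t|\le c\jb{y-x}}\jb{y-x}^{-2}e(t',y)\,dy\,dt'.$$

Let $1\le r\le|I|$. The times $t'\in I$ with $|t'-t|\le cr/2$ form a set of measure $\gtrsim r$. For each of them, Lemma \ref{fsp}(a) gives
$$\int_{r\le\jb{y-x}<2r}e(t,y)\,dy\le2\int_{r/2\le\jb{y-x}\le3r}e(t',y)\,dy.$$
Summing over these dyadic $r$ bounds the corresponding part of $\Phi$ by $C\Psi$. The rest of $\Phi$ is $\lesssim E/|I|$. This proves \eqref{Psi}.

\medskip\noindent\emph{Step 4. Conclusion.}
Insert \eqref{virial} in \eqref{LPsi} and integrate by parts twice. By \eqref{Psi} and Hardy's inequality, the boundary terms at $t_0$ and $t_1$ are bounded by
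$$\int|h\,\partial_th|\,\Phi+h^2\big(e*_x\jb x^{-2}\big)\,dx\lesssim E^2.$$
Hence $\iint W\Psi\lesssim E^2+\iint h^2\Theta$. We conclude by \eqref{Wpos}, \eqref{Psi} and the bound $\iint U\lesssim|I|E$.
\end{proof}

\section{Stability in the energy space}\label{S5}

\subsection{Result}

\begin{prop}\label{stab}
There is $\delta_0>0$, depending only on $p$, with the following property. Let $w$ be a solution of \eqref{NLW} on a compact interval $I$, let $t_0$ be an endpoint of $I$, and let $M>0$. Let $v$ be the solution with $\vec v(t_0)=P_{\le M}\vec w(t_0)$. Assume that $v$ is defined on $I$, and that
$$\|v\|_{Z(I)}\le\delta_0,\qquad\eta:=c_M(\vec w(t_0))\le\delta_0.$$
Then $h=w-v$ satisfies
\begin{equation}\label{out1}
\sup_{t\in I}\|\vec h(t)\|_{\HH^1}\lesssim M^{1-s_c}\eta.
\end{equation}
If $M=1$, then also, for all dyadic $k$ and $\varphi\in L^2$,
\begin{gather}
\iint\min(1,|h|)^5\lesssim\eta^4,\label{out2}\\
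\iint|e^{\pm itD}P_k\varphi|\,|h|^{p+1}\lesssim(k^{1/2}+k)\,\eta^2\|\varphi\|_{L^2}.\label{out3}
\end{gather}
\end{prop}

The constants depend neither on $|I|$ nor on any critical norm of $w$. We first estimate the waves emitted by $h$ itself.

\subsection{Retarded potentials}
In the setting of Section \ref{S3}, put
$$\JJ=\iint\min(1,|h|)^5,\qquad Q=|h|^p\,\mathbf 1_{\{|h|\le1\}}.$$
Then $|h|^p\le U+Q$ and $\iint Q\le\JJ$. Extend $Q$ by zero outside $I\times\R^3$. By Kirchhoff's formula, the retarded inverse of $\Box$ is the positive operator $\KK=\sum_r\KK_r$, where
$$\KK_rG(t,x)=\frac1{4\pi}\int_{r/2<|y|\le r}G(t-|y|,x+y)\,\frac{dy}{|y|}.$$

\begin{lem}\label{ret}
Assume $E\le1$. Then
\begin{gather*}
\iint\min(1,\KK U)^5\lesssim\II,\qquad\iint(\KK U)^2\Theta\lesssim E\,\II,\\
\iint(\KK Q)^5\lesssim E\JJ,\qquad\iint(\KK Q)^2\Theta\lesssim E\JJ,\\
\sup_I\|\min(1,\KK U)\|_{L^{15/4}_x}\lesssim E^{8/15},\qquad\sup_I\|\KK Q\|_{L^{15/4}_x}\lesssim\JJ^{4/15}.
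\end{gather*}
\end{lem}

\begin{proof}
\noindent\emph{Step 1. Preliminaries.}
The kernel of $\KK_r$ has mass $\lesssim r^2$, and
$$\|\KK_rG(t)\|_{L^1}\lesssim r\int_{t-r}^t\|G(t')\|_{L^1}\,dt'.$$
We have $\Theta\lesssim\sum_{\rho\ge1}\rho^{-3}e*_x\mathbf 1_{\{|x|\le\rho\}}$. A ball of radius $\rho$ covers a fraction $\lesssim\min(1,\rho^2/r^2)$ of a sphere of radius comparable to $r$. By Lemma \ref{fsp}(a), the adjoint of $\KK_r$ on $I\times\R^3$ thus satisfies
$$\KK_r^*\Theta(z)\lesssim\sum_{\rho\ge1}\min\big(r^2\rho^{-3},\rho^{-1}\big)\,E\big(z,\max(r,\rho)\big).$$
Together with \eqref{sums}, this gives
\begin{equation}\label{adj}
\KK_r^*\Theta\lesssim E,\qquad\sum_{r>1}r^{-1}\KK_r^*\Theta\lesssim\Phi.
\end{equation}

\medskip\noindent\emph{Step 2. Estimates on $\KK U$.}
Let $u_r=\KK_rU$. By Lemma \ref{fsp}(b), if $|t'-t|\le r$ and $|x'-x|\le r$, then $u_r(z')\lesssim E(z,r)/r$. Therefore
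\begin{gather*}
\|u_r\|_{L^\infty}\lesssim E/r,\qquad\|u_r(t)\|_{L^1}\lesssim r^2E,\\
\iint u_r^2=\iint U\,\KK_r^*u_r\lesssim r\iint U\,E(\cdot,r)\lesssim r(1+r)\,\II.
\end{gather*}
Write $\KK U=u'+u''$, with $u'=\sum_{r\le1}u_r$ and $u''=\sum_{r>1}u_r$. Summing the bounds above, we find
$$\iint(u')^2\lesssim\II,\qquad\|u'(t)\|_{L^2}\lesssim E.$$
Since $\min(1,u')^a\le(u')^2$ for $a\ge2$, and $\Theta\le E$, the three estimates hold for $u'$.

For $r>1$, interpolation gives
$$\iint u_r^5\lesssim E^3\II/r,\qquad\|u_r(t)\|_{L^{15/4}}\lesssim Er^{-1/5}.$$
The corresponding norms are summable in $r$. Finally,
$$(u'')^2\le2\sum_{r>1}u_r\sum_{r'\ge r}u_{r'}\lesssim E\sum_{r>1}r^{-1}u_r,$$
so \eqref{adj} yields $\iint(u'')^2\Theta\lesssim E\,\II$.

\medskip\noindent\emph{Step 3. Estimates on $\KK Q$.}
Let $\beta=\frac{p-2}{p+1}$. Since $p>5$, we have $\frac12<\beta<1$. H\"older's inequality and Lemma \ref{fsp}(b) give $\KK_rQ\lesssim E^{p/(p+1)}r^{-\beta}$. Also $\KK_rQ\lesssim r^2$, because $Q\le1$. Taking the geometric mean when $r\le1$, we get
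$$\|\KK_rQ\|_{L^\infty}\lesssim E^{1/3}a_r,\qquad a_r=\min(r^{1/2},r^{-\beta}).$$
By Step 1, it follows that
\begin{gather*}
\iint(\KK_rQ)^5\lesssim E^{4/3}a_r^4r^2\JJ,\qquad\iint(\KK_rQ)^2\Theta\lesssim a_rE\JJ,\\
\|\KK_rQ(t)\|_{L^{15/4}}^{15/4}\lesssim a_r^{11/4}r\JJ.
\end{gather*}
As $\beta>\frac12$, each right-hand side decays geometrically as $r\to0$ and as $r\to\infty$. The triangle inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{stab}}
By scaling and time reversal, we may assume $M=1$ and $I=[t_0,t_1]$. We may also assume $\vec w(t_0)\in\HH^3$. Indeed, replace it by $P_{\le M'}\vec w(t_0)$, let $M'\to\infty$, and use Proposition \ref{LWP}(c) and Fatou's lemma. We are then in the setting of Section \ref{S3}. Set
$$A=\eta+E^{1/2}+\sup_I\|h(t)\|_{L^{15/4}}.$$
Then $\|h(t)\|_{L^a}\lesssim A$ for $\frac{15}4\le a\le6$.

We will show that if $A\le\delta_1$, where $\delta_1$ is a small constant depending only on $p$, then
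\begin{equation}\label{goal}
A\lesssim\eta,\qquad\II+\JJ\lesssim A^4.
\end{equation}
This suffices. The quantity $A$, computed on $[t_0,\tau]$, is continuous in $\tau$. By Step 1 below, its limit as $\tau\to t_0$ is $\lesssim\eta$. If $\delta_0\ll\delta_1$, a continuity argument gives \eqref{goal} on $I$. Then \eqref{out1} and \eqref{out2} follow, and \eqref{out3} follows from Lemma \ref{couple}.

\medskip\noindent\emph{Step 1. The background and the data.}
By Proposition \ref{LWP}(c),
\begin{equation}\label{vbound}
\sup_I\|\vec v\|_{\HH^\sigma\cap\HH^3}+\|f(v)\|_{L^1(I,\dot H^{\sigma-1}\cap\dot H^2)}\lesssim\delta_0.
\end{equation}
In particular $|v|+|\partial v|\lesssim\delta_0$.

The pair $(q,r)=(p-1,\frac{6(p-1)}{p+1})$ is admissible in \eqref{Str}, with $s=\frac{p-3}{p-1}\in[\sigma-1,2]$. Hence $\|\partial v\|_{L^q_tL^r_x}\lesssim\delta_0$, and H\"older's inequality gives
\begin{equation}\label{vL1}
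\big\||v|^{p-2}\partial v\big\|_{L^1_tL^2_x}\lesssim\delta_0.
\end{equation}

By Duhamel's formula, $\partial v$ is a superposition of free waves $e^{\pm itD}\varphi$, cut off in time. By \eqref{vbound}, the total $\dot H^{\sigma-1}\cap\dot H^2$ norm of the data $\varphi$ is $\lesssim\delta_0$. Since $\sigma-1<\frac12$, Lemma \ref{couple} can be summed in $k$, and
\begin{equation}\label{vU}
\iint|\partial v|\,U\lesssim\delta_0\,\II^{1/2}.
\end{equation}

Finally, $\vec h(t_0)$ has frequencies at least $1$. Thus $\|\vec h(t_0)\|_{\HH^0\cap\HH^1}\lesssim\eta$, and \eqref{alg} gives $\int(e-d)(t_0)\,dx\lesssim\eta^2$.

\medskip\noindent\emph{Step 2. Decomposition of $h$.}
Let $H_1=H\,\mathbf 1_{\{|h|\le|v|\}}$. By \eqref{alg},
\begin{equation}\label{H1}
|H_1|\lesssim|v|^{p-1}|h|,\qquad|H-H_1|\lesssim U+Q.
\end{equation}
Let $h_1$ solve $\Box h_1=-H_1$, with $\vec h_1(t_0)=\vec h(t_0)$. Then
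\begin{equation}\label{point}
|h|\lesssim|h_1|+\KK U+\KK Q.
\end{equation}
Since $|v|^{p-1}$ has norm at most $\delta_0^{p-1}$ in $L^1_tL^3_x$,
$$\|H_1\|_{L^1_t(L^{5/3}_x\cap L^2_x)}\lesssim\delta_0A.$$
Now $L^{5/3}\subset\dot H^{-3/10}$. So $h_1$ is a superposition of free waves, cut off in time, whose total $\HH^{7/10}\cap\HH^1$ norm is $\lesssim\eta+\delta_0A$. By \eqref{Str}, Lemma \ref{weighted} and Minkowski's inequality,
\begin{equation}\label{h1}
\|h_1\|_{L^5_{t,x}}+\|h_1\|_{L^\infty_tL^{15/4}_x}\lesssim\eta+\delta_0A,\qquad\iint h_1^2\,\Theta\lesssim EA^2.
\end{equation}

\medskip\noindent\emph{Step 3. The spacetime integrals.}
The quantities $\II$ and $\JJ$ are finite, since $I$ is compact. By \eqref{point}, \eqref{h1} and Lemma \ref{ret},
$$\JJ\lesssim A^5+\II+E\JJ,\qquad\iint h^2\Theta\lesssim E\,(A^2+\II+\JJ).$$
Since $\|\Phi(t)\|_{L^6}\lesssim E$, we also have
$$\iint|v|^{p-1}h^2\Phi\le\|v\|_Z^{p-1}\,\|h\|^2_{L^\infty_tL^4_x}\,\|\Phi\|_{L^\infty_tL^6_x}\lesssim A^4.$$
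Proposition \ref{IM} now gives $\II\lesssim A^4+A^2(\II+\JJ)$. For $\delta_1$ small, we deduce $\II+\JJ\lesssim A^4$.

\medskip\noindent\emph{Step 4. Conclusion.}
By \eqref{alg}, \eqref{vL1}, \eqref{vU} and Step 3,
$$\iint b\lesssim\iint|\partial v|\big(|v|^{p-2}h^2+Q+U\big)\lesssim\delta_0\big(A^2+\JJ+\II^{1/2}\big)\lesssim\delta_0A^2.$$
Thus \eqref{energy} yields $E\lesssim\eta^2+\delta_0A^2$.

The part of $h(t)$ where $|h|>1$ has $L^{15/4}$ norm at most $\|h(t)\|_{L^6}^{8/5}$. For the remaining part we use \eqref{point}, \eqref{h1} and Lemma \ref{ret}. Altogether,
$$\|h(t)\|_{L^{15/4}}\lesssim A^{8/5}+\eta+\delta_0A+E^{8/15}+\JJ^{4/15}.$$
Hence $A\lesssim\eta+\delta_0^{1/2}A+A^{16/15}$. This proves \eqref{goal} when $\delta_0$ and $\delta_1$ are small. \qed

\section{Proofs of the theorems}\label{S6}

We apply Proposition \ref{stab} twice. The first application is forward in time, at a very low frequency. The second is backward from $T_+$, at very high frequencies.

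\subsection{Existence of the asymptotic profile}
We prove Theorem \ref{T2}(a). Choose $M_0$ so small that $c_{M_0}(\vec w(0))\le\delta_0$, and that the solution $v$ with data $P_{\le M_0}\vec w(0)$ is global with $\|v\|_{Z(\R)}\le\delta_0$. This is possible by \eqref{env} and Proposition \ref{LWP}(a). After rescaling, $M_0=1$.

Proposition \ref{stab} applies on every compact interval $[0,t_1]\subset[0,T_+)$. So \eqref{out1}--\eqref{out3} hold on $[0,T_+)$. In particular, $\vS(-t)\vec w(t)$ is bounded in $\HH^{s_c}+\HH^1$. It remains to show that, for each $M$,
\begin{equation}\label{Duh}
\int_0^tP_{\le M}\vS(-t')\big(0,f(w(t'))\big)\,dt'
\end{equation}
converges in $\HH^{s_c}$ as $t\to T_+$.

By \eqref{H1}, we can write
$$f(w)=f(v)+H_1+H_2+H_3,\qquad|H_2|\lesssim Q,\quad|H_3|\lesssim U.$$
On $[0,T_+)$ we have $f(v)\in L^1_t\dot H^{s_c-1}$. Moreover $H_1\in L^1_tL^2_x$ by \eqref{out1}, and $H_2\in L^1_tL^1_x$ by \eqref{out2}. By Bernstein's inequality, these three terms give absolutely convergent integrals in \eqref{Duh}.

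For a compact interval $J\subset[0,T_+)$, let
$$y(J)=\int_JP_{\le M}\vS(-t')(0,H_3(t'))\,dt'.$$
Take finitely many disjoint intervals $J_i$ and arbitrary signs. The dual form of \eqref{out3} gives
$$\Big\|\sum_i\pm\,y(J_i)\Big\|_{\HH^{s_c}}\lesssim\sum_{k\le4M}k^{s_c-1}(k^{1/2}+k)=:C_M<\infty.$$
Averaging the square over the signs, we get $\sum_i\|y(J_i)\|^2_{\HH^{s_c}}\lesssim C_M^2$. Hence $y([0,t])$ satisfies the Cauchy criterion as $t\to T_+$, and \eqref{Duh} converges. \qed

\subsection{Scattering}
We prove Theorem \ref{T2}(b). If $w$ scatters, then $g\in\HH^{s_c}$ and $\vec w$ is bounded in $\HH^{s_c}$. So \eqref{crit} follows from \eqref{high}.

Conversely, assume \eqref{crit}. Let $A=\|g\|_{\HH^{s_c}}+1$ and $\delta=\min(\delta(A),\delta_0/2)$. Choose $T_0\in[0,T_+)$ such that
$$\|S(t)g\|_{Z([T_0,T_+))}\le\delta/2.$$

\medskip\noindent\emph{Step 1. Choice of times.}
Let $M$ be large. By \eqref{crit}, there are $M'\ge4M$ and times $\tau$ arbitrarily close to $T_+$ such that
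$$\EE\big(P_{>M'}\vec w(\tau)\big)\le M^{-2s_c}.$$
By part (a), as $\tau\to T_+$,
\begin{gather*}
\|P_{\le M}\vec w(\tau)\|_{\HH^\sigma}\to\|P_{\le M}g\|_{\HH^\sigma},\\
\|(P_{\le M'}-P_{\le M})\vec w(\tau)\|_{\HH^{s_*}}\to\|(P_{\le M'}-P_{\le M})g\|_{\HH^{s_*}}\le\|P_{>M}g\|_{\HH^{s_*}}.
\end{gather*}
Using \eqref{high} and \eqref{env}, we can therefore choose times $t_M\to T_+$ such that, as $M\to\infty$,
$$c_M(\vec w(t_M))\to0,\qquad\|P_{\le M}\vS(-t_M)\vec w(t_M)-g\|_{\HH^{s_c}}\to0.$$

\medskip\noindent\emph{Step 2. Backward stability.}
Let $v_M$ be the solution with data $P_{\le M}\vec w(t_M)$ at time $t_M$. For large $M$, these data have norm at most $A$. Their free evolution has norm at most $\delta$ in $Z([T_0,t_M])$. By Proposition \ref{LWP}(a), $v_M$ is defined on $[T_0,t_M]$, and
$$\|v_M\|_{Z([T_0,t_M])}\le2\delta\le\delta_0.$$
Proposition \ref{stab}, applied from the endpoint $t_M$, gives
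$$\sup_{T_0\le t\le t_M}\|w(t)-v_M(t)\|_{L^6}\lesssim M^{1-s_c}\longrightarrow0.$$
A subsequence of $v_M$ thus converges to $w$ almost everywhere on $[T_0,T_+)\times\R^3$. By Fatou's lemma, $\|w\|_{Z([T_0,T_+))}\le2\delta$. By Proposition \ref{LWP}(b), $T_+=\infty$ and $w$ scatters. \qed

\subsection{Proof of Theorem \ref{T1}}
Assume that $\|\vec w(t_n)\|_{\HH^{s_c}}\le A$ for some sequence $t_n\to T_+$. By Theorem \ref{T2}(a), $\|P_{\le M}g\|_{\HH^{s_c}}\le A$ for every $M$, so $g\in\HH^{s_c}$. By \eqref{high},
$$\EE\big(P_{>M}\vec w(t_n)\big)\lesssim M^{-2(s_c-1)}(A^2+A^{p+1}).$$
Thus \eqref{crit} holds, and $w$ is global and scatters. Negative times follow by time reversal. \qed

\appendix
\section{Proof of the estimate along causal curves}\label{App}

We prove Proposition \ref{curve}. It suffices to show that, for $\rho>0$ and dyadic $k$,
\begin{equation}\label{tube}
\rho^{-3}\int_I\int_{|x-\gamma(t)|\le\rho}|S(t)P_kg|^2\,dx\,dt\lesssim(1+k\rho)^{-1/2}\,k^2\|g\|^2_{\HH^0},
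\end{equation}
for $g$ with Fourier support in $\{k/4\le|\xi|\le4k\}$. Indeed, summing over $\rho\ge1$ produces a factor $1+\log(1/k)$ if $k\le1$, and a factor $k^{-1/2}$ if $k\ge1$. The square roots can then be summed over $k$, using the $\HH^{7/10}$ norm for $k\le1$ and the $\HH^1$ norm for $k\ge1$.

By scaling, we take $k=1$. A function $u$ of frequency comparable to $1$ satisfies $|u|^2\lesssim|u|^2*\jb x^{-10}$. So the case $\rho<1$ follows from the case $\rho=1$, applied to translates of $\gamma$. We assume $\rho\ge1$ from now on.

\medskip\noindent\emph{Step 1. Reduction to a model kernel.}
The kernel of $P_1^2D^{-2}\cos(tD)$ is
$$K(t,x)=\frac{\psi(|x|-t)+\psi(|x|+t)}{|x|},$$
where $\psi$ is an \emph{odd} Schwartz function. Let $B$ be the ball of radius $\rho$ centered at $0$. By the $TT^*$ argument, we must show that
$$K\big(t-t',\,\gamma(t)-\gamma(t')+y-y'\big)$$
is the kernel of an operator of norm $\lesssim\rho^{5/2}$ on $L^2(I\times B)$.

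Set $\tau=|t-t'|$ and $\tau_0=10\rho^{5/2}$. For fixed $t,t'$, the operator in $y$ has norm $\lesssim1$. Hence the region $\tau\le\tau_0$ contributes $O(\rho^{5/2})$.

Write $\gamma(t)-\gamma(t')=(\tau-\ell)\omega$, with $|\omega|=1$ and $0\le\ell=\ell(t,t')\le\tau$. For $\tau\ge\tau_0$, the kernel equals
\begin{equation}\label{model}
\tau^{-1}\psi\big(\omega\cdot(y-y')-\ell\big)+O(\rho^2\tau^{-2}).
\end{equation}
If $\ell\le\tau/2$, this follows by expanding $|(\tau-\ell)\omega+y-y'|$. If $\ell>\tau/2$, both the kernel and the main term are $O(\tau^{-2})$. By Schur's test, the remainder contributes $O(\rho^5/\tau_0)=O(\rho^{5/2})$.

For fixed $t,t'$, the main term of \eqref{model} has norm $\lesssim\rho^2/\tau$ on $L^2(B)$. If $\ell\ge4\rho$, its norm is $\lesssim\rho^3\ell^{-2}/\tau$.

\medskip\noindent\emph{Step 2. Partitions adapted to $\ell$.}
The function $\ell$ is continuous and nonnegative. By the triangle inequality,
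$$\ell(t,t'')\ge\ell(t,t')+\ell(t',t'')\qquad\text{for }t\le t'\le t''.$$
Given $\lambda>0$, cut $I$ into finitely many consecutive intervals $I_n$ whose endpoints satisfy $\ell=\lambda$, except that $\ell\le\lambda$ for the last one. Two points of the same interval satisfy $\ell\le\lambda$. Two points with $\ell\le2\lambda$ lie in intervals whose indices differ by at most $3$.

By Hilbert's inequality, $1/\tau$ is a bounded kernel between any two disjoint intervals. Therefore the kernel $1/\tau$, restricted to pairs that lie in different intervals and satisfy $\ell\le2\lambda$, is bounded on $L^2(I)$ uniformly in $\lambda$. In particular,
\begin{equation}\label{Hilb}
\tau^{-1}\mathbf 1_{\{\lambda<\ell\le2\lambda\}}\quad\text{is bounded on }L^2(I),\text{ uniformly in }\lambda.
\end{equation}

Summing over dyadic $\lambda\ge1$, we see that the pairs with $\ell>1$ contribute $O(\rho^2\log(2\rho))$. Now fix the partition with $\lambda=1$. The pairs with $\ell\le1$ that lie in different intervals contribute $O(\rho^2)$.

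\medskip\noindent\emph{Step 3. Pairs in the same interval.}
Let $t>t'$ lie in $I_n$, with $\tau\ge\tau_0$. Let $\omega_n$ be the direction of the total displacement of $\gamma$ over $I_n$. The function $s\mapsto s-\omega_n\cdot\gamma(s)$ is nondecreasing, and increases by at most $1$ on $I_n$. Hence $(\tau-\ell)(1-\omega\cdot\omega_n)\le1$, and $|\omega-\omega_n|\lesssim\tau^{-1/2}$. If $t<t'$, the same holds with $-\omega_n$ in place of $\omega_n$.

Since $\psi$ is odd, in both cases the main term of \eqref{model} equals
$$\frac{\psi(\omega_n\cdot(y-y'))}{t-t'}+O\Big(\frac{\ell+\rho\,\tau^{-1/2}}{\tau}\,\jb{\omega_n\cdot(y-y')}^{-2}\Big).$$
The first term, restricted to $\tau\ge\tau_0$, is the tensor product of a truncated Hilbert transform with an operator of norm $\lesssim\rho^2$ on $L^2(B)$.

In the second term, the factor $\jb{\omega_n\cdot(y-y')}^{-2}$ has norm $\lesssim\rho^2$ on $L^2(B)$. The kernel $\ell/\tau$ is bounded on $L^2(I_n)$, by \eqref{Hilb} summed over dyadic $\lambda<1$. The kernel $\rho\,\tau^{-3/2}\mathbf 1_{\{\tau\ge\tau_0\}}$ is bounded by Schur's test. The intervals $I_n$ are disjoint, so these pairs contribute $O(\rho^2)$ in total. This proves \eqref{tube}. \qed

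\end{document}
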